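\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{exa}[theo]{Example}
\newtheorem{rems}[theo]{Remarks}

\title[When do the $k$-secant lines fill up the space?]{When do the $k$-secant lines fill up the space?\\ The filling theorem and the initial degree theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^N$ be a smooth, connected, complex projective variety of dimension $n$ and codimension $c\geq3$. If the $k$-secant lines to $X$ fill up $\PP^N$, then $k(c-1)\leq N-1$ and $X$ lies on no hypersurface of degree $<k$. We prove that these two conditions are also sufficient, for every $k$, as soon as $n$ is large with respect to $c$. This answers in large dimension the main question of Gruson and Peskine. The proof shows that the least Chern root of the normal bundle, when it is not too large, is the least degree of an equation of $X$.
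\end{abstract}

\maketitle

\section{Introduction}

The chords of a smooth curve $C\subset\PP^3(\CC)$ cover the space unless $C$ is a plane curve, whereas its $3$-secant lines never do. The two failures have different causes:

1) a line meeting a plane twice is contained in it,

2) the $3$-secant lines depend on too few parameters.

Both obstructions persist in higher dimension. Throughout, $X\subset\PP^N$ is a smooth, connected, complex projective variety of dimension $n$ and codimension $c\geq2$. A $k$-secant is a line cutting on $X$ a finite scheme of degree at least $k$. The \emph{initial degree} $s=s(X)$ is the least degree of a hypersurface containing $X$. If the $k$-secants fill up $\PP^N$, then $k\leq s$ by B\'ezout's theorem, and $k(c-1)\leq N-1$ by the $k$-secant lemma of L.~Gruson and C.~Peskine \cite{GP}.

Are there other obstructions? This is the main question raised in \cite[Section 5]{GP}. For $k=2$, F.~Zak's theorem on linear normality \cite{Zak} says that there is none when $n>2c-4$. For $k=3$ and surfaces in $\PP^4$, A.~Aure \cite{Aure} showed that the elliptic quintic scrolls are the only exceptions. The multisecants of subcanonical varieties of codimension $2$ were studied by Z.~Ran \cite{Ran}, who derived from them his criterion for complete intersections. In higher codimension their existence has had to be assumed, as in C.~Brandigi's results on higher normality \cite{Bra}. Gruson and Peskine conjecture that there is a function $\phi$ such that the $k$-secants fill up the space whenever $k\leq s$ and $N-1-(k+1)(c-1)>\phi(k)$ \cite[Conjecture 5.7]{GP}.

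We show that in large dimension the two necessary conditions are sufficient as they stand.

\begin{theo}[Filling Theorem]\label{filling}
For every $c\geq3$ there is an integer $n_0(c)$ with the following property. Let $X\subset\PP^N$ be smooth, of codimension $c$ and dimension $n\geq n_0(c)$, and let $k\geq1$.

1) The $k$-secant lines to $X$ fill up $\PP^N$ if and only if
$$k(c-1)\leq N-1\quad\mbox{and}\quad k\leq s(X).$$

2) More generally, let $k=k_1+\dots+k_r$ with $k_i>0$. The lines $L$ such that $L\cap X$ contains a divisor $k_1x_1+\dots+k_rx_r$ of $L$ fill up $\PP^N$ if and only if $kc-r\leq N-1$ and $k\leq s(X)$.
\end{theo}

\begin{rems}
1) The bound $n_0(c)$ depends neither on $k$ nor on the degree of $X$.

2) The general projection theorem of \cite{GP} says that each multiple locus $X_{\{k_1,\dots,k_r\}}$ of a general projection is empty or of the expected dimension. Part 2) decides between the two cases.

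3) We do not compute $n_0(c)$. The conjecture of Gruson and Peskine also concerns fixed $k$ and unbounded $c$, and in that range we do not prove it.
\end{rems}

Let $\cN$ be the normal bundle of $X$ and $h$ the hyperplane class. We always assume $n\geq3c$. By the theorems of Barth and Larsen \cite[Sections 3.2 and 3.5]{Laz}, we have $H^1(\cO_X)=0$, the Picard group is generated by $\cO_X(1)$, and
$$c(\cN)=(1+d_1h)\cdots(1+d_ch)\quad\mbox{in }H^*(X,\CC)$$
for some complex numbers $d_a$, which we call the \emph{Chern roots} of $X$. Put $e(t)=\prod(d_a-t)$. The $k$-secants through a general point form a cone of degree $e(0)e(1)\cdots e(k-1)/k!$ (Proposition \ref{count}). So the whole difficulty is to turn a numerical coincidence $e(m)=0$ into an equation of $X$.

We normalize slopes so that $\cO_X(t)$ has slope $t$. We write $\mu_1\leq\dots\leq\mu_c$ for the Harder--Narasimhan slopes of $\cN$, repeated according to the ranks, and we put $\mu=\mu_1$. Since $\cN(-1)$ is globally generated, $\mu\geq1$.

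\begin{theo}[Initial Degree Theorem]\label{initial}
Fix $c\geq2$ and $0<\theta<1$. If $n$ is large enough and $\mu\leq\theta n$, then

1) $\mu=s(X)$;

2) $s(X)$ is a Chern root, and the Chern roots different from $s(X)$ have real part $>s(X)$;

3) the multiplicity of this root is $h^0(\cI_X(s))$, and the differentials of a basis of $H^0(\cI_X(s))$ are independent at every point of $X$.
\end{theo}

The partial derivatives of an equation of degree $s$ cannot all vanish on $X$. Hence
\begin{equation}\label{inj}
H^0(\cI_X(s))\to H^0(\cN^*(s))\ \mbox{ is injective, and }\ \mu\leq s.
\end{equation}
The theorem therefore applies when $s\leq\theta n$. By Proposition \ref{slopes}, it also applies when some Chern root has modulus at most $\theta'n$, for a fixed $\theta'<\theta$.

Its conclusions are those predicted by Hartshorne's conjecture on complete intersections \cite{Har74}. For varieties of degree $<n$, which are Fano, T.~Fedorov \cite{Fed} recently compared the Chern roots with the degrees of the quotients of $\cN$ by means of extremal rays. Our varieties have arbitrary degree and are usually of general type, so we need other tools.

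In section 2 we prove that, in large dimension, the Chern roots are close to the slopes. We use total positivity and Bogomolov's inequality. In codimension $2$, locating the Chern roots by the positivity of Segre classes is a classical device (see \cite{HS}).

In section 3 we deduce a vanishing theorem for the twisted tensor powers of $\cN^*$. The bundles involved are not known to have nef duals. We use instead G.~Chen's numerical criterion for the $J$-equation \cite{Chen}, which provides a metric whose curvature has large trace.

Theorem \ref{initial} is proved in section 4. The vanishing theorem yields a K\"unneth formula for the lowest cohomology classes of $\cN^*$. The vanishing of $\Lambda^{c+1}\cN^*$ then limits their number and their parity. This step is in the spirit of the syzygy theorem of Evans and Griffith \cite{EG}.

Theorem \ref{filling} follows in section 5. Section 6 contains examples and questions. One of the examples disproves Zak's connectedness conjecture for singular varieties, in the form stated in \cite{GP}.

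The words ``$n$ large'' always refer to a bound depending only on $c$ and on the constants fixed beforehand.

\section{The Chern roots and the slopes of the normal bundle.}

Let $T$ be an irreducible projective variety of dimension $f$, and $h$ a nef class with $h^f>0$. For a cohomology class $\alpha$ of degree $2i$ we put $\langle\alpha\rangle=\alpha h^{f-i}/h^f$. If $\eta$ is nef, the Khovanskii--Teissier inequalities \cite[Section 1.6]{Laz} give
\begin{equation}\label{KT}
0\leq\langle\eta^i\rangle\leq\langle\eta\rangle^i,\qquad0\leq i\leq f.
\end{equation}
We shall combine this with the following elementary fact.

\begin{lem}\label{rec}
Given $m\geq1$ and $0<\varepsilon<1$, there is an integer $f_0=f_0(m,\varepsilon)$ with the following property. Let $\Pi$ be a polynomial of degree $m$ whose roots have modulus at least $R>0$. Let $\ell$ be a linear form on $\CC[z]_{\leq f_0}$ which vanishes on the multiples of $\Pi$. If $|\ell(z^i)|\leq((1-\varepsilon)R)^i$ for all $i\leq f_0$, then $\ell(1)\neq1$.
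\end{lem}

\begin{proof}
We may assume $R=1$ and $\Pi(0)=1$. Let $Q$ be the Taylor polynomial of $1/\Pi$ of degree $f_0-m$. On the circle $|z|=1-\varepsilon/2$ we have $|1/\Pi|\leq(2/\varepsilon)^m$, and the moduli of the coefficients of $\Pi$ add up to at most $2^m$. The polynomial $\Pi Q-1$ involves only the monomials $z^i$ with $f_0-m<i\leq f_0$. By Cauchy's estimates, their coefficients have modulus at most $(4/\varepsilon)^m(1-\varepsilon/2)^{-i}$. Therefore
$$|\ell(1)|=|\ell(\Pi Q-1)|\leq m\Big(\frac4\varepsilon\Big)^m\Big(\frac{1-\varepsilon}{1-\varepsilon/2}\Big)^{f_0-m},$$
which is $<1$ for $f_0$ large.
\end{proof}

\begin{pro}\label{slopes}
Fix $\varepsilon>0$. For $n$ large, the Chern roots can be numbered so that $|d_a-\mu_a|\leq\varepsilon\mu_a$ for all $a$.
\end{pro}

\begin{proof}
Consider a sequence of varieties of codimension $c$ with $n\to\infty$, and number the roots by increasing modulus. It is enough to show that $d_a/\mu_a\to1$ along a subsequence. We pass to subsequences freely, so that all the bounded quantities below converge and the ranks in the Harder--Narasimhan filtration are constant.

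Call $j$ a \emph{break} if $j=c$ or $\mu_j<\mu_{j+1}$. For a break $j$, the bundle $\cN$ has a torsion free quotient with slopes $\mu_1,\dots,\mu_j$. On a suitable smooth birational model $X'\to X$, all these quotients become, modulo torsion, vector bundles $\cQ_j$. They are globally generated. We compute $\langle\ \rangle$ on $X'$ and put
$$\lambda_j=\langle c_1(\cQ_j)\rangle=\mu_1+\dots+\mu_j.$$
The Schur classes of $\cQ_j$ have nonnegative degree \cite[Theorem 12.1]{Ful}, and $c_1^i$ is a positive integral combination of all those of codimension $i$. By \eqref{KT}, for every homogeneous symmetric polynomial $\varphi$ in $j$ variables,
\begin{equation}\label{bound}
\langle\varphi(\cQ_j)\rangle=O(\lambda_j^{\deg\varphi}).
\end{equation}

The slopes may have very different orders of magnitude, and we treat them from the top down. For a break $b$, consider the following assertion.

\smallskip
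$(A_b)$ \emph{We have $\langle\varphi(\cQ_b)\rangle=\varphi(d_1,\dots,d_b)+o(\lambda_b^{\deg\varphi})$ for all $\varphi$. Moreover, $d_a/\mu_a\to1$ and $\mu_a/\lambda_b\to\infty$ for $a>b$.}
\smallskip

Clearly $(A_c)$ holds. Assume $(A_b)$. By \eqref{bound}, the $d_a/\lambda_b$ are bounded for $a\leq b$. For these $a$ put $x_a=\lim d_a/\lambda_b$ and $y_a=\lim\mu_a/\lambda_b$. Then $\sum x_a=\sum y_a=1$.

\smallskip
1) \emph{The $x_a$ are real and nonnegative.} All Schur polynomials are nonnegative at $(x_1,\dots,x_b)$, hence so are all skew Schur polynomials. These are the minors of the Toeplitz matrix of the coefficients of $\prod(1+x_az)$. A polynomial with totally nonnegative Toeplitz matrix has only real nonpositive zeros, by the theorem of Aissen, Schoenberg and Whitney \cite{ASW}. So $0\leq x_1\leq\dots\leq x_b$.

\smallskip
2) \emph{For every break $j\leq b$ we have $x_1+\dots+x_j\leq y_1+\dots+y_j$.} The line bundle $\det\cQ_j$ is a quotient of $\Lambda^j\cN$. Its class $\eta$ thus satisfies
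$$\prod_{|I|=j}(\eta-d_Ih)=0,\qquad d_I=\sum_{a\in I}d_a.$$
If $I\not\subset\{1,\dots,b\}$, then $|d_I|/\lambda_b\to\infty$ by $(A_b)$. Divide the corresponding factors by $-d_I$ and pass to the limit. The linear form $\ell(z^i)=\lim\langle\eta^i\rangle/\lambda_b^i$ then vanishes on the multiples of $\prod(z-x_I)$, the product being taken over the subsets $I\subset\{1,\dots,b\}$ with $j$ elements. We have $\ell(1)=1$, and $0\leq\ell(z^i)\leq(y_1+\dots+y_j)^i$ by \eqref{KT}. Lemma \ref{rec} gives the claim.

\smallskip
3) \emph{We have $x_a=y_a$ for all $a\leq b$.} Summation by parts and 2) give $\sum y_a(x_a-y_a)\geq0$, that is
$$\sum x_a^2-\sum y_a^2\geq\sum(x_a-y_a)^2.$$
On the other hand, $\cQ_b$ is filtered by $h$-semistable bundles $\cG$ whose slopes are the $\mu_a$, $a\leq b$. Bogomolov's inequality, which holds for the nef class $h$ \cite[Theorem 3.2]{Lan}, and the Hodge index theorem give
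$$\langle c_1(\cG)^2-2c_2(\cG)\rangle\leq\langle c_1(\cG)\rangle^2/\operatorname{rk}\cG.$$
Adding these inequalities and using $(A_b)$, we find $\sum x_a^2\leq\sum y_a^2$.

\smallskip
Let $b'<b$ be the number of $y_a$ equal to zero. We now know that $d_a/\mu_a\to1$ for all $a>b'$. If $b'=0$ we are done. Otherwise $b'$ is a break, and it remains to prove $(A_{b'})$.

Put $\lambda=\max(\lambda_{b'},|d_{b'}|)$, so that $\lambda=o(\lambda_b)$, and put $x'_a=\lim d_a/\lambda$ for $a\leq b'$. Let $\CC[e_1,\dots,e_{b'}]$ be the ring of symmetric polynomials in $b'$ variables. Define a linear form on it by $\ell(\varphi)=\lim\langle\varphi(\cQ_{b'})\rangle/\lambda^{\deg\varphi}$ for $\varphi$ homogeneous. Let $\chi(z)=z^{b'}-e_1z^{b'-1}+\cdots$ be the generic monic polynomial.

Evaluated on $\cQ_{b'}$, the polynomial $\chi$ divides $\prod_{a\leq c}(z-d_ah)$. Rescale by $\lambda$, divide the factors of index $a>b'$ by their constant terms, and pass to the limit. We find that $\ell$ vanishes on the ideal generated by the coefficients of the remainder of $\prod_{a\leq b'}(z-x'_a)$ modulo $\chi$. Up to sign, these coefficients are the $e_i-e_i(x')$. Hence $\ell(\varphi)=\varphi(x')$ for all $\varphi$.

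If $\lambda_{b'}/\lambda$ tended to $0$, then \eqref{bound} would give $x'=0$, contrary to the definition of $\lambda$. So $\lambda=O(\lambda_{b'})$, and $(A_{b'})$ holds.
\end{proof}

\section{A vanishing theorem for the conormal bundle.}

We use the following theorem. It is \cite[Theorem 1.11]{Chen}, in which the auxiliary function is taken to be a nonnegative constant.

\begin{theo}[G.~Chen]\label{chen}
Let $\omega$ and $\chi$ be K\"ahler forms on a compact connected manifold $Y$ of dimension $m$, and let $C,\epsilon>0$. Assume that
$$\int_T\big(C-(m-p)\epsilon\big)\,\omega^p-p\,\chi\wedge\omega^{p-1}\geq0$$
for every subvariety $T\subset Y$ of dimension $p=1,\dots,m$. Then the class of $\omega$ contains a K\"ahler form $\omega'$ with $\tr_{\omega'}\chi\leq C$ everywhere.
\end{theo}

A \emph{test variety} is a resolution of singularities $Z$ of an irreducible subvariety of $X$ of codimension at most $c$, such that $h-\Delta_0$ is ample on $Z$ for some effective $\QQ$-divisor $\Delta_0$ with simple normal crossings. By Hironaka's theorem, every such subvariety has a resolution of this kind. In particular $X$ is a test variety. We omit pullbacks from the notation.

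\begin{pro}\label{van}
Fix $w\geq1$ and $\varepsilon>0$. For $n$ large, for every test variety $Z$ and every $\tau\in[0,1]$,
$$H^i\big(Z,(\cN^*)^{\otimes w}(t)\big)=0\qquad\mbox{if }\ t\leq\tau w\mu\ \mbox{ and }\ i\leq(1-\tau-\varepsilon)n.$$
\end{pro}

\begin{proof}
Fix $\kappa>0$, small with respect to $\varepsilon$. By Proposition \ref{slopes}, all Chern roots have modulus at least $(1-\kappa)\mu$. Put $R=(1-\kappa)^2\mu$, $a=\kappa\mu$ and $f_0=f_0(c,\kappa)$.

Choose a rational number $0<\delta\leq\kappa$ such that $w\Delta$ has coefficients $<1$, where $\Delta=\delta\Delta_0$. Let $Z'\to Z$ be a smooth finite cover on which $w\Delta$ becomes integral \cite[Proposition 4.1.12]{Laz}. By the trace map, our group is a direct summand of $H^i(Z',(\cN^*)^{\otimes w}(t)(w\Delta))$.

Let $\pi:Y\to Z'$ be the fiber product of $w$ copies of the bundle of rank one quotients of $\cN$, with tautological classes $\xi_1,\dots,\xi_w$. Its dimension $m$ differs from $n$ by a bounded amount. Write $t=t^+-t^-$ with $t^\pm=\max(\pm t,0)$, and put
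$$\eta=\frac1w\Big(\sum\xi_j+t^-h\Big),\quad A=\delta h-\Delta,\quad\omega=\eta+ah+A,\quad L=\sum\xi_j-th-w\Delta.$$
The classes $\eta$ and $A$ are semiample on $Y$, the class $\omega$ is ample, and $L$ is a line bundle with
\begin{equation}\label{L}
c_1(L)/w=\omega-(a+\delta+t^+/w)h,\qquad0\leq a+\delta+t^+/w\leq(\tau+2\kappa)\mu.
\end{equation}

\smallskip
1) \emph{The numerical condition.} Each $\xi_j$ is nef and satisfies $\prod_{l=1}^c(\xi_j-d_lh)=0$. By \eqref{KT} and Lemma \ref{rec}, we have $\xi_jh^{f-1}\geq Rh^f$ on every subvariety of dimension $f\geq f_0$. (This is trivial when $h^f=0$.) The same inequality follows for $\eta$.

Let $T\subset Y$ have dimension $p$, and put $u_j=\binom pja^j\,T\cdot\eta^{p-j}h^j$. For $f_0\leq j<p$, apply the inequality to the effective cycle $T\cdot\eta^{p-j-1}$. It gives $(j+1)u_{j+1}\leq(am/R)u_j$. Hence $\sum ju_j\leq(f_0+am/R)\sum u_j$, which means that
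$$p\,T\cdot h(\eta+ah)^{p-1}\leq C_0\,T\cdot(\eta+ah)^p,\qquad C_0=\frac{f_0}a+\frac mR.$$
Apply this to the effective cycles $T\cdot A^{p-q}$, and add the results with the weights $\binom pq$. We obtain $p\,T\cdot h\omega^{p-1}\leq C_0\,T\cdot\omega^p$.

\smallskip
2) \emph{The metric.} Represent $h$ by the semipositive Fubini--Study form and $\omega$ by a K\"ahler form. Theorem \ref{chen} applies to $\chi=h+\epsilon\omega$ and $C=C_0+2m\epsilon$. Taking $\epsilon$ small, we get a K\"ahler form $\omega'$ in the class $\omega$ with $\tr_{\omega'}h\leq C_0+1/\mu$.

By \eqref{L}, the bundle $L$ has a metric whose curvature has eigenvalues $wy_1,\dots,wy_m$ with respect to $\omega'$, where $y_j\leq1$ and
$$\sum y_j\geq m-(\tau+2\kappa)\Big(\frac{f_0}\kappa+\frac m{(1-\kappa)^2}+1\Big)\geq\Big(1-\tau-\frac\varepsilon2\Big)n.$$
The last inequality holds for $\kappa$ small and $n$ large. On $(p,q)$-forms with values in $L^{-1}$, the curvature term of the Bochner--Kodaira--Nakano identity has the eigenvalues
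$$w\Big(\sum_jy_j-\sum_{j\in I}y_j-\sum_{j\in J}y_j\Big),\qquad|I|=p,\ |J|=q$$
(see \cite[Chapter VII]{Dem}). Therefore $H^q(Y,\Omega^p_Y\otimes L^{-1})=0$ for $p+q<(1-\tau-\varepsilon/2)n$.

\smallskip
3) \emph{Descent to $Z'$.} We argue as in Le Potier's theorem. Put $g=w(c-1)$. On $\PP^{c-1}$ the sheaf $\Omega^l(-1)$ is acyclic for $l<c-1$. So in the filtration of $\Omega_Y^g$ by the degree along $Z'$, only the quotient $\omega_{Y/Z'}$ contributes to the direct image. Relative duality gives
$$R\pi_*(\Omega_Y^g\otimes L^{-1})=(\cN^*)^{\otimes w}(t)(w\Delta)[-g].$$
We conclude by 2), with $p=g$ and $q=i+g$.
\end{proof}

\section{Proof of Theorem \ref{initial}}

We first reduce to the case where $\mu$ is comparable with $n$. Choose an integer $l\geq1$ with $\theta n/2\leq l\mu\leq\theta n$. Let $\varphi:\PP^N\to\PP^N$ raise general coordinates to the power $l$. The variety $X'=\varphi^{-1}(X)$ is smooth by Kleiman's transversality theorem, and connected since $2n\geq N$. Its normal bundle is $\varphi^*\cN$, so the Chern roots and the slopes are multiplied by $l$.

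The polynomial ring is free over the subring generated by the $l$-th powers of the coordinates. Hence $s(X')=ls$ and $H^0(\cI_{X'}(ls))=\varphi^*H^0(\cI_X(s))$. The theorem for $X'$ therefore implies the theorem for $X$, and we assume from now on that
$$\theta n/2\leq\mu\leq\theta n.$$
We put
$$\gamma=\frac1{100c^2},\qquad\delta=\frac{(1-\theta)\gamma}2,\qquad K=\lceil(1+\delta)\mu\rceil.$$
For $n$ large, $K\leq(1+\gamma)\mu$. The theorem will be deduced from the next proposition.

\begin{pro}\label{structure}
For $n$ large, there is an exact sequence of vector bundles
$$0\to\cP\to\cN^*\to\cQ\to0$$
with the following properties. The bundle $\cP$ has an increasing filtration with successive quotients $\cO_X(-m_1),\dots,\cO_X(-m_a)$, where $m_1\leq\dots\leq m_a<K$. All the slopes of $\cQ^*$ are $\geq K$.
\end{pro}

We work in the bounded derived category of coherent sheaves, and tensor products are derived. The \emph{level} of a class in $H^i(\cE(t))$ is $i+t$, and its \emph{degree} is $i$. We say that $\cE$ \emph{has level $\geq\rho$ below $D$} if $H^i(\cE(t))=0$ whenever $i<D$ and $i+t<\rho$. A nonzero class of level $\rho$ and degree $<D$ is then called a \emph{corner class}.

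\begin{lem}\label{kunP}
Let $\cE$ and $\cF$ be complexes on $\PP^N$, of level $\geq\rho$ below $D$ and of level $\geq\rho'$ below $D'$ respectively. Put $D''=D+D'-N-1$. Then $\cE\otimes\cF$ has level $\geq\rho+\rho'$ below $D''$. The product of a corner class of $\cE$ and a corner class of $\cF$ is nonzero if its degree is $<D''$.
\end{lem}

\begin{proof}
Let $S$ be the homogeneous coordinate ring and $\mathfrak m$ its irrelevant ideal. Consider $\Gamma\cE=\bigoplus_tR\Gamma(\cE(t))$ as a complex of graded $S$-modules. Then $R\Gamma_{\mathfrak m}(\Gamma\cE)=0$ and $\Gamma(\cE\otimes\cF)=\Gamma\cE\otimes_S\Gamma\cF$.

The truncation $\tau_{<D}\Gamma\cE$ has finitely generated cohomology. Its local cohomology vanishes in degrees $\leq D$, being that of $(\tau_{\geq D}\Gamma\cE)[-1]$. By the Auslander--Buchsbaum formula, its minimal free resolution $F$ lies in cohomological degrees $\geq D-N$. Define $F'$ in the same way for $\cF$. The cone of $F\otimes_SF'\to\Gamma(\cE\otimes\cF)$ is an iterated extension of
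$$F\otimes_S\tau_{\geq D'}\Gamma\cF,\qquad\tau_{\geq D}\Gamma\cE\otimes_SF',\qquad\tau_{\geq D}\Gamma\cE\otimes_S\tau_{\geq D'}\Gamma\cF.$$
These have no cohomology in degrees $<D''$. So $F\otimes_SF'$ computes the cohomology of $\cE\otimes\cF$ in these degrees.

Computing $F\otimes_S\CC$ with the Koszul complex shows that the generators of $F$ have level $\geq\rho$. Likewise those of $F'$ have level $\geq\rho'$. Hence $F\otimes_SF'$ is zero in levels $<\rho+\rho'$. Its part of level $\rho+\rho'$ is the tensor product over $\CC$ of the parts of $F$ and $F'$ of levels $\rho$ and $\rho'$. Since the differential raises the level by one, this part contains no nonzero boundary.
\end{proof}

We now remove the corner classes of $\cN^*$ one at a time. Put $B_0=\cN^*$. Given $B_{j-1}$, let $\rho_j$ be the largest integer $\rho\leq K$ such that $B_{j-1}$ has level $\geq\rho$ below $n-c$. If $\rho_j=K$ we stop. Otherwise we choose a corner class $\alpha_j\in H^{q_j}(B_{j-1}(t_j))$, with $q_j+t_j=\rho_j$, and define $B_j$ by the triangle
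\begin{equation}\label{cone}
\cO_X(-t_j)[-q_j]\xrightarrow{\ \alpha_j\ }B_{j-1}\to B_j.
\end{equation}
We call $B_0,\dots,B_r$ \emph{admissible} if $r\leq c$ and, for $1\leq j\leq r$:

a) $t_j\geq(1-\gamma)\mu$, and $q_j$ is even and nonnegative;

b) the cohomology sheaves of $B_j$ are locally free, and they vanish in negative degrees and in positive even degrees.

In the next three lemmas, $B_0,\dots,B_r$ is admissible and $n$ is large. The first one shows in particular that $\rho_{r+1}$ is well defined.

\begin{lem}\label{position}
Let $j\leq r$. If $H^q(B_j(t))\neq0$ with $q<n-c$ and $q+t<K$, then $t\geq(1-\gamma)\mu$ and $0\leq q\leq2\gamma\mu$. Moreover $\rho_1\leq\dots\leq\rho_{r+1}$.
\end{lem}

\begin{proof}
We have $q\geq0$ by b). By \eqref{cone}, either $H^{q+1-q_i}(\cO_X(t-t_i))\neq0$ for some $i\leq j$, or $H^q(\cN^*(t))\neq0$. In the first case, $t\geq t_i$ by Kodaira's vanishing theorem.

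In the second case, $t>0$ by Le Potier's vanishing theorem \cite[Section 7.3]{Laz}. Write $t=(1-u)\mu$ and suppose $u>0$. Proposition \ref{van} gives $q>(u-\delta)n$, while $q\leq(u+\delta)\mu\leq\theta(u+\delta)n$. Hence $(1-\theta)u<2\delta$, that is $u<\gamma$. In both cases $q\leq(\delta+\gamma)\mu\leq2\gamma\mu$.

Finally, let $i<n-c$ and $i+t<\rho_j$, with $1\leq j\leq r$. The group $H^{i+1-q_j}(\cO_X(t-t_j))$ is zero unless it is $H^0(\cO_X)$, and $1$ is mapped to $\alpha_j\neq0$. So $H^i(B_j(t))=0$, which shows $\rho_j\leq\rho_{j+1}$.
\end{proof}

\begin{lem}\label{kunX}
Let $Z$ be a test variety and $\cG=B_{j_1}\otimes\dots\otimes B_{j_p}$, with $p\leq2c+1$ and $j_1,\dots,j_p\leq r$. Then the pullback of $\cG$ to $Z$ has level $\geq\rho_{j_1+1}+\dots+\rho_{j_p+1}$ below $n/(10c)$. If the classes $\alpha_{j_1+1},\dots,\alpha_{j_p+1}$ are defined, their product is nonzero on $Z$.
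\end{lem}

\begin{proof}
We first check that, for $1\leq a\leq c$,
\begin{equation}\label{tor}
H^{i+a}(Z,\cG\otimes\Lambda^a\cN^*(t))=0\qquad\mbox{if }\ i\leq n/(8c)\ \mbox{ and }\ i+t\leq pK.
\end{equation}
By b) we may assume $i\geq-a$, so that $t\leq pK+c$. Decompose each factor of $\cG$ by \eqref{cone}, and consider a term with $u$ line bundle factors. It is a direct summand of a group $H^{i'}(Z,(\cN^*)^{\otimes w}(t'))$ with $w=p-u+a$, with $i'\leq i+a+u$, and with
$$t'\leq p(1+\gamma)\mu+c-u(1-\gamma)\mu\leq\Big(p-u+\frac12\Big)\mu\leq\Big(1-\frac1{6c}\Big)w\mu.$$
For the last inequality, note that $w\geq p-u+1$ and $2(p-u+1)\leq6c$. Since $w\leq3c+1$ and $i'\leq n/(7c)$ for $n$ large, this group vanishes by Proposition \ref{van}.

We now prove the lemma by induction on $p$, with $n/(10c)$ replaced by the larger bound $D_p=\lfloor n/(8c)\rfloor-p(2c+1)$. Let $\nu:Z\to X$ and $\iota:X\to\PP^N$ be the natural maps. For $p=0$, the complex $R\nu_*\cO_Z$ has level $\geq0$ below $n-c$ by the Kawamata--Viehweg theorem, and $1$ is a corner class.

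For $p>0$, put $\cE=R\nu_*\cO_Z\otimes B_{j_1}\otimes\dots\otimes B_{j_{p-1}}$ and $B=B_{j_p}$. Lemma \ref{kunP} applies to $\iota_*\cE\otimes\iota_*B$, with $D''=D_{p-1}+(n-c)-N-1=D_p$. Consider the product map
$$\iota_*\cE\otimes\iota_*B=\iota_*(\cE\otimes L\iota^*\iota_*B)\to\iota_*(\cE\otimes B).$$
The functor $L\iota^*\iota_*$ is given by a kernel on $X\times X$ whose cohomology sheaves are the $\mathcal Tor_a(\cO_X,\cO_X)=\Lambda^a\cN^*$, placed on the diagonal. So the fiber of the product map is an iterated extension of the complexes $\iota_*(\cE\otimes B\otimes\Lambda^a\cN^*)[a]$, for $1\leq a\leq c$.

By \eqref{tor}, in degrees $<D_p$ the product map is bijective in levels $<pK$ and injective in levels $\leq pK$. By Lemma \ref{position}, the product of the corner classes has degree at most $2p\gamma\mu\leq n/(20c)$. Both assertions follow.
\end{proof}

\begin{lem}\label{step}
If $\rho_{r+1}<K$, then $B_0,\dots,B_{r+1}$ is admissible.
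\end{lem}

\begin{proof}
We begin by showing that $q_{r+1}$ is even and $r<c$. For a complex $B$, let $\Lambda^wB$ be the direct summand of $B^{\otimes w}$ on which the symmetric group acts by the sign, with the Koszul sign rule. For $j\leq r$ the integer $q_j$ is even, so $\Lambda^i(\cO_X(-t_j)[-q_j])=0$ for $i\geq2$. Representing \eqref{cone} by a short exact sequence of complexes of vector bundles, we get triangles
\begin{equation}\label{wedge}
\Lambda^{w-1}B_j(-t_j)[-q_j]\to\Lambda^wB_{j-1}\to\Lambda^wB_j.
\end{equation}
Put $\sigma_j=\rho_j$ for $j\leq r$ and $\sigma_j=\rho_{r+1}$ for $j>r$. This sequence is nondecreasing. For $w\leq2c+1$ and $0\leq j\leq r$, the complex $\Lambda^wB_j$ has level
$$\geq\sigma_{j+1}+\dots+\sigma_{j+w}\quad\mbox{below }n/(10c).$$
For $j=r$ this is Lemma \ref{kunX}, and it follows for smaller $j$ from \eqref{wedge}.

In particular, the third term of \eqref{wedge} has level $\geq\sigma_j+\dots+\sigma_{j+w-1}$. So the first arrow is injective in this level. In other words, a corner class of $\Lambda^{w-1}B_j$ produces a corner class of $\Lambda^wB_{j-1}$, whose degree is larger by $q_j$, as long as the degrees remain below $n/(10c)$.

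Suppose that $q_{r+1}$ is odd or that $r=c$. Put $p=c+1$ if $q_{r+1}$ is odd, and $p=1$ otherwise. The class $\alpha_{r+1}^{\otimes p}$ belongs to the summand $\Lambda^pB_r$, and it is a corner class by Lemma \ref{kunX}. Going down $r$ times, we obtain a nonzero class of $\Lambda^{p+r}\cN^*$. This is legitimate because $p+r\leq2c+1$ and all the degrees met are at most $2(2c+1)\gamma\mu\leq n/(20c)$. But $p+r>c$, so $\Lambda^{p+r}\cN^*=0$. This contradiction and Lemma \ref{position} prove a) and $r+1\leq c$.

If $q_{r+1}\geq2$, then b) is clear from \eqref{cone}, and $\mathcal H^0(B_{r+1})=\mathcal H^0(B_r)$.

If $q_{r+1}=0$, then $\alpha_{r+1}$ comes from a nonzero section of the vector bundle $\mathcal H^0(B_r)(t_{r+1})$, which has rank at most $c$. Suppose that this section has a zero. Then it vanishes on a subvariety of codimension at most $c$, and $\alpha_{r+1}$ becomes zero on a test variety. This contradicts Lemma \ref{kunX}. So b) holds, and $\mathcal H^0(B_{r+1})$ is the quotient of $\mathcal H^0(B_r)$ by a subbundle $\cO_X(-t_{r+1})$.
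\end{proof}

\begin{proof}[Proof of Proposition \ref{structure}]
By Lemma \ref{step}, the construction stops with an admissible sequence such that $\rho_{r+1}=K$. Put $\cQ=\mathcal H^0(B_r)$. We have just seen that $\cQ$ is a quotient bundle of $\cN^*$, and that the kernel $\cP$ is filtered by the $\cO_X(-t_j)$ with $q_j=0$. For these $j$, the numbers $t_j=\rho_j$ are nondecreasing and $<K$.

By b) and Lemma \ref{kunX},
$$H^0(\cQ^{\otimes p}(t))=H^0(B_r^{\otimes p}(t))=0\qquad\mbox{for }1\leq p\leq c,\ t<pK.$$
A subsheaf of $\cQ$ of rank $p$ has determinant $\cO_X(-t)$ for some $t$, and it gives a nonzero section of $\Lambda^p\cQ(t)$. So its slope $-t/p$ is at most $-K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{initial}]
Consider the exact sequence $0\to\cQ^*\to\cN\to\cP^*\to0$. Since $\mu<K$, we have $a\geq1$. The slopes of $\cP^*$ lie between $m_1$ and $m_a<K$. Hence they are $\mu_1,\dots,\mu_a$, and the remaining slopes of $\cN$ are $\geq K$. As $\cO_X(m_1)$ is a quotient of $\cN$, we get $\mu=m_1$.

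The integers $m_1,\dots,m_a$ form part of the list of Chern roots. Suppose that one of the remaining roots has real part $\leq\mu$. Then there are $a+1$ roots whose real parts add up to at most $\sum m_i+\mu$. By Proposition \ref{slopes}, this sum is at least $(1-\varepsilon)(\sum m_i+K)$. Since $K\geq(1+\delta)\mu$ and $\sum m_i+K\leq2c\mu$, this is impossible for $\varepsilon<\delta/(2c)$. Thus $\mu$ is a root, all the roots different from $\mu$ have larger real part, and the multiplicity $\beta$ of $\mu$ is the number of $m_i$ equal to $\mu$.

As $H^1(\cO_X)=0$, the first $\beta$ steps of the filtration form a subbundle $\cO_X(-\mu)^\beta\subset\cN^*$. The quotient has slopes $<-\mu$. So $H^0(\cN^*(\mu))$ has dimension $\beta$ and spans a trivial subbundle of rank $\beta$.

It remains to lift these sections to equations. We claim that $H^1(S^p\cN^*(\mu))=0$ for all $p\geq2$. Put $\cF=\cN^*\otimes\cN^*$ and $u=p-2$, so that $S^p\cN^*$ is a direct summand of $\cF\otimes S^u\cN^*$. By Proposition \ref{van},
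\begin{equation}\label{low}
H^0(\cF(t))=H^1(\cF(t))=H^1(\cF\otimes\cN^*(t))=0\qquad\mbox{for }t\leq\mu.
\end{equation}
This settles the case $u=0$. For $u\geq1$, let $V=H^0(\cO_{\PP^N}(1))$, and let $\mathcal J$ be the cokernel of $\cN^*\to V\otimes\cO_X(-1)$. There is an exact sequence
$$0\to S^u\cN^*\to S^uV\otimes\cO_X(-u)\to S^{u-1}V\otimes\mathcal J(1-u).$$
By \eqref{low}, we have $H^1(\cF(\mu-u))=0$ and $H^0(\cF\otimes\mathcal J(\mu+1-u))=0$. The claim follows.

Consequently, every section of $(\cI_X/\cI_X^2)(\mu)$ lifts to a section of $\cO(\mu)$ on the formal completion of $\PP^N$ along $X$. Since $X$ is connected of positive dimension, such a section is a polynomial \cite[Chapter III, Section 3]{Har70}. So $H^0(\cI_X(\mu))\to H^0(\cN^*(\mu))$ is surjective. Together with \eqref{inj}, this shows that $s=\mu$ and that the map is bijective. The three assertions are proved.
\end{proof}

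\section{Proof of Theorem \ref{filling}}

Let $P\in\PP^N$ be a general point. We identify $\PP^N\setminus\{P\}$ with the total space of $\cO(1)$ over the space $\PP^{N-1}$ of lines through $P$. Let $M_l$ be the scheme of all $(L,x_1,\dots,x_l)$ such that $P\in L$ and the divisor $x_1+\dots+x_l$ of $L$ is contained in $X$. Thus $M_0=\PP^{N-1}$ and $M_1=X$.

By the Aligned Ordered Hilbert Scheme Theorem \cite[Theorem 1.6]{GP}, the scheme $M_l$ is empty or smooth of pure dimension $N-1-l(c-1)$. It is finite over $\PP^{N-1}$, and we measure its degree with the class $h$ of $\cO(1)$.

The following formula is due to Ran \cite{Ran} in codimension $2$, and to Brandigi \cite{Bra} for zero loci of sections of vector bundles. We include a proof in our setting.

\begin{pro}\label{count}
If $k(c-1)\leq N-1$, then $\deg M_k=e(0)e(1)\cdots e(k-1)$.
\end{pro}

\begin{proof}
Let $g_l:M_l\to M_{l-1}$ forget the last point. It is enough to show that, in rational homology,
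\begin{equation}\label{push}
g_{l*}[M_l]=e(l-1)\,h^{c-1}\cap[M_{l-1}].
\end{equation}
For $l=1$ this is the self-intersection formula $\deg X=e(0)$.

Let $z$ be the fiber coordinate on the total space of $\cO(1)$ over $M_{l-1}$, and let $z_i$ be the coordinate of $x_i$. The pullback of $\cI_X$ to this total space is the product of $\prod_{i<l}(z-z_i)$ and the ideal of $M_l$. So the normal bundle of $M_l$ in it is the pullback of $\cN(1-l)$ by the last point. The virtual normal bundle of $g_l$ is therefore $\cN(1-l)-\cO(1)$. Its Chern class of codimension $c-1$ is $(e(l-1)-e(l))h^{c-1}$.

In $M_l\times_{M_{l-1}}M_l$, the diagonal is defined by the single equation $z_l=z_{l+1}$. Dividing the differences of the equations by $z_{l+1}-z_l$ identifies the double point scheme of $g_l$ with $M_{l+1}$, which is empty or of the expected dimension. The double point formula \cite[Theorem 9.3]{Ful} now gives
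$$g_{l+1*}[M_{l+1}]=g_l^*g_{l*}[M_l]-\big(e(l-1)-e(l)\big)h^{c-1}\cap[M_l].$$
This proves \eqref{push} by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{filling}]
In both parts, the conditions are necessary by B\'ezout's theorem and \cite[Theorem 1.6]{GP}.

Conversely, assume $k(c-1)\leq N-1$ and $k\leq s$. Since $c\geq3$, we have $k-1\leq n/(c-1)\leq n/2$. If $\mu\leq3n/4$, all the Chern roots have real part at least $s\geq k$, by Theorem \ref{initial}. If $\mu>3n/4$, they have real part $>n/2$, by Proposition \ref{slopes}. In both cases none of $e(0),\dots,e(k-1)$ is zero. By Proposition \ref{count}, the scheme $M_k$ is not empty. This proves 1).

For 2), the inequality $kc-r\leq N-1$ implies $k(c-1)\leq N-1$. So $M_k$ is nonempty, of dimension $N-1-k(c-1)\geq k-r$. The required coincidences among the $k$ points are given by $k-r$ equations $z_i=z_j$. These are sections of the ample bundle $\cO(1)$ on the projective scheme $M_k$, so they have a common zero.
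\end{proof}

\section{Examples, questions and conjectures}

\textsc{Examples}

\begin{exa}
Some lower bound on $n$ is needed in Theorem \ref{filling}. The four \textsc{Severi varieties} \cite{Zak} have $(n,c)=(2,3)$, $(4,4)$, $(8,6)$ and $(16,10)$. They are nondegenerate and satisfy $2(c-1)\leq N-1$, yet their chords sweep out only a cubic hypersurface.
\end{exa}

\begin{exa}\label{sym}
Smoothness is needed, however large $n$ is. Let $W$ be the projective variety of \textsc{symmetric matrices} of size $a\geq4$ and corank at least $2$. It has codimension $3$, and its ideal is generated by the minors of size $a-1$. The integer $k=a-1$ satisfies both conditions of Theorem \ref{filling}.

Let $M(t)$ be a one-parameter family of matrices whose determinant has $a$ zeros, counted with multiplicity. At a zero where the elementary divisors have orders $e_1\geq\dots\geq e_a$, the minors of size $a-1$ generate an ideal of order $e_2+\dots+e_a$. So the family meets the locus of corank $\geq2$ in a scheme of degree
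\begin{equation}\label{length}
a-\sum_{\rm zeros}e_1.
\end{equation}
This number reaches $a-1$ exactly when $M(t)=0$ for some $t$. A line through a general point does not contain the zero matrix, so the $(a-1)$-secants to $W$ do not fill up the space.
\end{exa}

\begin{exa}
Zak's connectedness conjecture, as stated in \cite[Conjecture 5.10]{GP}, concerns a nondegenerate irreducible variety, possibly singular, with $N-1\geq(k+1)(c-1)$. It asserts that, for a general projection to $\PP^{N-1}$, the locus of points whose fiber has degree $\geq k$ is connected. In this form it fails for every $k\geq3$.

Put $a=k+1$ and $N=a(a+1)/2$. Let $M$ be a symmetric matrix of size $a$ whose entries are general quadrics on $\PP^N$, and let $W$ be its locus of corank $\geq2$. It is normal of codimension $3$ and connected, hence irreducible. We have $N-1\geq2a=(k+1)(c-1)$.

The matrix $M$ vanishes at $2^N$ points. At such a point $x$ its entries are local coordinates, so $W$ has embedding dimension $N$ there and is nondegenerate. For $P$ general, the line $Px$ meets $W$ only at $x$, and $\det M$ vanishes on this line to order exactly $a$ at $x$. Apply \eqref{length} in a neighborhood of $x$. It shows that $Px$ is a $k$-secant and that no other nearby line through $P$ is one. The locus in question therefore has at least $2^N$ isolated points.

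The fibers over these points are supported at singular points of $W$. The example says nothing about smooth varieties.
\end{exa}

\textsc{Questions and conjectures}

\medskip
Our first question concerns the bound $n_0(c)$. The only non-effective step above is the limit argument of Proposition \ref{slopes}.

\emph{Does Theorem \ref{filling} hold with $n_0(c)$ linear in $c$?}

A positive answer would give the first part of \cite[Conjecture 5.7]{GP} for $c\geq3$ and all large $k$.

The hypothesis $\mu\leq\theta n$ of Theorem \ref{initial} serves to keep the corner classes in low cohomological degree (Lemma \ref{position}). Removing it would prove the following consequence of Hartshorne's conjecture.

\begin{conj}
For $n$ large with respect to $c$, the least Harder--Narasimhan slope of the normal bundle of $X$ equals $s(X)$ and is a Chern root of $X$.
\end{conj}

\end{document}
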